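\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\GG}{\mathcal G}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\HA}{H^{1,1}_{\rm A}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\tS}{\tilde S}

\begin{document}
\title{Minimal Models of Pluriclosed Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact complex threefold with a pluriclosed metric has a minimal model if and only if its canonical class is pseudo-effective in Aeppli cohomology. This holds in particular when the Kodaira dimension is non-negative. The model is reached by divisorial contractions and flips, all of which preserve the pluriclosed condition. We also prove a base point free theorem for nef and big adjoint Aeppli classes on threefolds.
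\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The theory of minimal models applies to every compact complex surface, K\"ahler or not. In higher dimensions it has been developed under a projectivity or K\"ahler hypothesis. Minimal models of projective threefolds exist by the work of Mori and others \cite{Mor88,KM98}. H\"oring and Peternell \cite{HP16} constructed them for K\"ahler threefolds with pseudo-effective canonical class; see also \cite{DH23,HP24}. Hacon and Xie \cite{HX26} have recently extended the main results of \cite{BCHM10} to K\"ahler varieties of any dimension.

A Hermitian metric $\omega$ is \emph{pluriclosed}, or SKT, if $dd^c\omega=0$. Every compact complex surface has such a metric \cite{Gau77}. So do all K\"ahler manifolds, and many other manifolds, for instance the Calabi--Eckmann threefold $S^3\times S^3$. The class is stable under blowing up \cite{FT09}, and the pluriclosed flow of Streets and Tian \cite{ST13} moves the Aeppli class of $\omega$ along the ray $[\omega]+tK_X$. This leads to the following question.

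\begin{problem}\label{p-main}
Let $X$ be a compact pluriclosed manifold with pseudo-effective canonical class. Can one reach a model with nef canonical class by divisorial contractions and flips, without leaving the pluriclosed category?
\end{problem}

A pluriclosed manifold in Fujiki's class $\mathcal C$ is K\"ahler \cite{Chi14}. Hence no non-K\"ahler case of the problem can be reduced to the K\"ahler theory by a change of model. Outside class $\mathcal C$ one has the relative program for projective morphisms \cite{Nak87,Fuj22}, and results for some locally conformally K\"ahler manifolds \cite{OV23}. We know of no general result on Problem \ref{p-main} in dimension greater than two. In this paper we solve it for threefolds.

We use the words \emph{nef}, \emph{big} and \emph{pseudo-effective} in the sense of Aeppli cohomology. They are defined, together with singular pluriclosed threefolds, in Definition \ref{d-pos}. A nef class is non-negative on all closed positive currents of bidimension $(1,1)$, and so on all curves. A smooth threefold is pluriclosed in the sense of that definition exactly when it has a pluriclosed metric.

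\begin{theorem}\label{t-mmp}
Let $X$ be a compact pluriclosed threefold which is smooth or, more generally, terminal and strongly $\Q$-factorial. The following are equivalent.
\begin{enumerate}
\item $K_X$ is pseudo-effective.
\item There is a finite sequence of divisorial contractions and flips
\[X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_n\]
such that every $X_i$ is pluriclosed, terminal and strongly $\Q$-factorial, and $K_{X_n}$ is nef.
\item $X$ is bimeromorphic to a terminal threefold with nef canonical class.
\end{enumerate}
\end{theorem}

Condition (1) follows from pseudo-effectivity in the usual sense, so we obtain the next statement.

\begin{corollary}\label{c-kappa}
Let $X$ be a compact complex manifold of dimension three with a pluriclosed metric. If $\kappa(X)\geq0$, or if $K_X$ has a singular metric with semipositive curvature current, then $X$ has a minimal model as in Theorem \ref{t-mmp}(2).
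\end{corollary}

Condition (1) is strictly weaker than these hypotheses. The product of a standard Hopf surface and an elliptic curve has $c_1=0$ in real cohomology, so its canonical class is nef in our sense, although it has a non-zero effective anticanonical divisor.

The contractions in Theorem \ref{t-mmp} come from our second result, a base point free theorem for Aeppli classes. When $X$ is smooth, a \emph{positive} class is the class of a pluriclosed metric.

\begin{theorem}\label{t-bpf}
Let $X$ be a normal compact threefold with isolated singularities such that $K_X$ is $\Q$-Cartier. Let $h$ be a positive class on $X$, and assume that $\alpha=K_X+h$ is nef and big. Then there is a projective bimeromorphic morphism $f\colon X\to Z$ onto a normal threefold such that $-K_X$ is $f$-ample and $\alpha$ is a positive class on $Z$. In particular, $Z$ is pluriclosed and $f$ contracts exactly the $\alpha$-trivial curves.
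\end{theorem}

For K\"ahler classes on klt varieties, the contraction exists by \cite{HX26}, and the fact that extremal contractions preserve the K\"ahler condition is due to Hacon, Li and Xie \cite[Theorem 1.2]{HLX26}. For a smooth threefold with pseudo-effective canonical class, Theorem \ref{t-bpf} applies at the time when the ray $[\omega]+tK_X$ leaves the cone of pluriclosed metrics. This is the conjectural maximal existence time of the pluriclosed flow \cite[Conjecture 5.2]{ST13}.

We do not treat adjoint classes that are not big. In particular, we do not prove that a pluriclosed threefold without a minimal model is uniruled, which would be the analogue of \cite{Ou25}.

\subsection{Strategy of the proof}
The K\"ahler arguments use the intersection numbers $\alpha^3$ and $\alpha^2\cdot S$, and the description of the null locus in \cite{CT15}. Aeppli classes cannot be multiplied, so we work instead with their pairing with closed positive currents.

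On a resolution, a multiple of $\alpha$ is $A+D$, where $A$ is the class of a pluriclosed metric and $D$ is an effective divisor. This reduces all positivity questions to the components of $D$, which may be non-K\"ahler surfaces. The key observation is that those components cause no trouble. On a non-K\"ahler surface, a closed positive current $T$ which is non-negative on all curves is $d$-exact. Thus $D\cdot T=0$, and $\alpha$ is positive on $T$ because $A$ is. So $\alpha$ can degenerate along a surface only if that surface is K\"ahler, and there we argue by adjunction, following \cite{HP16}. We deduce that the equivalence classes generated by $\alpha$-trivial curves are compact analytic sets.

To contract such a set $F$, we cut it out by holomorphic functions on every thickening of $D$ and apply Fujiki's blowing down theorem. The obstructions to extending a function lie in a finite-dimensional space, so some polynomial in the function extends. Passing through thickenings in order to use Fujiki's theorem is also the approach of \cite{HP24,HX26}. A second reduction to the components of $D$ shows that $\alpha$ is positive on the quotient $Z$. The steps of the minimal model program are then taken over $Z$, where everything is projective.

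\subsection{Organization of the paper}
Section 2 introduces positivity of Aeppli classes and recalls the results that we quote. Section 3 describes the $\alpha$-trivial curves. Theorem \ref{t-bpf} is proved in Section 4, and Theorem \ref{t-mmp} and Corollary \ref{c-kappa} in Section 5.

\section{Preliminaries}

A \emph{threefold} is a normal connected compact complex space of dimension three. \emph{Curves} and \emph{surfaces} in a threefold are irreducible and compact, but need not be normal. A threefold is \emph{strongly $\Q$-factorial} if every reflexive sheaf of rank one has an invertible reflexive power. For the remaining terminology of the minimal model program see \cite{KM98,Fuj22}.

A \emph{resolution} of $X$ is a projective bimeromorphic morphism $\pi\colon W\to X$ with $W$ smooth. We use the following consequences of resolution of singularities and of Hironaka's Chow lemma \cite{Hir75}. Bimeromorphic threefolds have a common resolution. Every resolution is dominated by one whose exceptional locus is the support of a divisor $E\geq0$ with $-E$ relatively ample. If $X$ is smooth, then every resolution has such a divisor, and is dominated by a sequence of blow-ups with smooth centers.

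We also use the negativity lemma \cite[Lemma 1.3]{Wan21}: if $\pi$ is a proper bimeromorphic morphism of normal complex spaces, $-B$ is a $\pi$-nef $\R$-Cartier divisor and $\pi_*B\geq0$, then $B\geq0$.

\subsection{Currents and Aeppli classes}
Let $W$ be a compact complex manifold. We write $\PP(W)$ for the cone of $d$-closed positive currents of bidimension $(1,1)$, and $\|T\|$ for the mass of $T$ with respect to a fixed Hermitian metric.

Let $Y\subset W$ be analytic. By the Skoda--El Mir theorem, a closed positive current of finite mass on $W\setminus Y$ extends by zero to a closed current on $W$. In particular, if $T\in\PP(W)$, then $\mathbf 1_YT$ and $\mathbf 1_{W\setminus Y}T$ lie in $\PP(W)$. By the support theorems, $\mathbf 1_YT$ is a combination of curves if $\dim Y\leq1$, and is the direct image of an element of $\PP(Y)$ if $Y$ is a submanifold. See \cite[Chapter III, \S2]{Dem12}.

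The real Aeppli group is
\[
\HA(W)=\frac{\{\text{smooth real $(1,1)$-forms $\eta$ with $dd^c\eta=0$}\}}{\{(du)^{1,1}\mid u\text{ a smooth real $1$-form}\}}.
\]
For $a=[\eta]$ and $T\in\PP(W)$, the number $a\cdot T=\langle T,\eta\rangle$ is well defined. Divisors and line bundles have classes in $\HA(W)$. We call a class \emph{Hermitian} if it contains a positive definite form. This is an open condition.

The first part of the next lemma is the duality argument of Harvey and Lawson \cite{HL83}.

\begin{lemma}\label{l-dual}
Let $W$ be a compact complex manifold.
\begin{enumerate}
\item A class $a\in\HA(W)$ is Hermitian if and only if $a\cdot T>0$ for all non-zero $T\in\PP(W)$.
\item If $T\in\PP(W)$ has no mass on a prime divisor $P$, then $P\cdot T\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Necessity is clear. If the affine space of representatives of $a$ misses the open cone of positive definite forms, then the Hahn--Banach theorem gives a current $T\neq0$ which is non-negative on the cone and non-positive on the affine space. Thus $T$ is positive and vanishes on all $(du)^{1,1}$. So $T\in\PP(W)$ and $a\cdot T\leq0$.

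(2) Let $s$ be the canonical section of $\OO_W(P)$ and $\theta$ the curvature of a smooth metric, so that $dd^c\log|s|^2=[P]-\theta$. For $\delta>0$ we have
\[\theta+dd^c\log(|s|^2+\delta)\geq\frac{\delta}{|s|^2+\delta}\,\theta .\]
Pair this with $T$ and let $\delta\to0$, using dominated convergence.
\end{proof}

\begin{lemma}\label{l-lift}
If $\rho\colon W'\to W$ is a resolution of a smooth threefold, then $\rho_*\PP(W')=\PP(W)$.
\end{lemma}
\begin{proof}
Let $T\in\PP(W)$ and let $\Sigma\subset W$ be the image of the exceptional locus. Then $\mathbf 1_\Sigma T$ is a combination of curves. Since $\rho$ is projective, each of them is the image of a curve in $W'$. So we may assume that $T$ has no mass on $\Sigma$.

Take $E\geq0$ with support $\rho^{-1}(\Sigma)$ and $-E$ relatively ample, and a Hermitian metric $g$ on $W$. For a suitable metric on $\OO_{W'}(E)$, with curvature $\theta$, and small $\epsilon>0$, the form $g'=\rho^*g-\epsilon\theta$ is positive definite. On $W\setminus\Sigma$ it equals $g+dd^cu$, where $u=\epsilon\log|s_E|^2$ tends to $-\infty$ along $\Sigma$. Let $\chi_j$ be a smooth convex function which is constant near $-\infty$ and equal to the identity on $[-j,\infty)$. Then $\chi_j(u)$ is smooth on $W$ and $g+dd^c\chi_j(u)\geq0$. Hence
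\[\int_{\{u>-j\}}T\wedge g'\leq\langle T,g+dd^c\chi_j(u)\rangle=\langle T,g\rangle .\]
So $T$ has finite mass on $W'\setminus\Supp E$. Its extension by zero is the required lift.
\end{proof}

\subsection{Pluriclosed threefolds}
Let $X$ be a threefold. A \emph{class} is an element of $\varinjlim\HA(W)$, where $W$ runs over the resolutions of $X$. This space is a bimeromorphic invariant, and we omit pull-backs from the notation. A class \emph{descends to $X$} if it has degree zero on all curves contracted by $W\to X$. Every $\Q$-line bundle on $X$ gives such a class. A \emph{Hermitian form} on $X$ is a $(1,1)$-form which is induced, in local embeddings, by smooth positive definite forms.

\begin{definition}\label{d-pos}
Let $a$ be a class, defined on a resolution $\pi\colon W\to X$.
\begin{enumerate}
\item $a$ is \emph{nef} if $a\cdot T\geq0$ for all $T\in\PP(W)$.
\item $a$ is \emph{positive on $X$} if it descends to $X$ and there is a Hermitian form $g$ on $X$ with $a\cdot T\geq\langle T,\pi^*g\rangle$ for all $T\in\PP(W)$.
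\item $a$ is \emph{big} if on some resolution it is the sum of a Hermitian class and an effective $\R$-divisor.
\end{enumerate}
We say that $X$ is \emph{pluriclosed} if there is a positive class on $X$. In that case a class $a$ is \emph{pseudo-effective} if $a+b$ is big for every big class $b$.
\end{definition}

By Lemma \ref{l-lift}, conditions (1) and (2) do not depend on $W$. A decomposition as in (3) exists on all higher resolutions, because the pull-back of a Hermitian class becomes Hermitian after subtracting a small effective exceptional divisor. In particular, a sum of big classes is big.

\begin{lemma}\label{l-basic}
Let $h$ be a positive class on a threefold $X$.
\begin{enumerate}
\item Let $\varphi\colon Y\to X$ be a projective bimeromorphic morphism of threefolds and $L$ a $\varphi$-ample $\Q$-line bundle. Then $h+\epsilon L$ is positive on $Y$ for $0<\epsilon\ll1$. For $Y=X$ this applies to every $\Q$-line bundle.
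\item The class $h$ is big, and every nef class is pseudo-effective.
\item Suppose that $a$ descends to $X$ and that $a+E$ is pseudo-effective for an $\R$-divisor $E$ which is exceptional over $X$. Then $a$ is pseudo-effective.
\item If $X$ is smooth, then $h$ is the class of a pluriclosed metric on $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) There is a curvature form $\theta$ of $L$ such that $\varphi^*g+\epsilon\theta$ is a Hermitian form on $Y$ for small $\epsilon>0$. Add $\epsilon L\cdot T$ to both sides of the inequality in Definition \ref{d-pos}(2).

(2) Take a resolution with an exceptional divisor $E\geq0$ such that $-E$ is relatively ample. By (1) and Lemma \ref{l-dual}(1), $h-\epsilon E$ is Hermitian. By the same lemma, the sum of a nef class and a Hermitian class is Hermitian.

(3) For $\epsilon>0$ write $a+\epsilon h+E=A+D$ on a resolution, with $A$ Hermitian and $D\geq0$. Then $-(D-E)$ is nef over $X$ and the push-forward of $D-E$ is effective. So $D-E\geq0$, and $a+\epsilon h$ is big. If $b$ is big, then so is $b-\epsilon h$ for small $\epsilon$, and hence so is $a+b$.

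(4) We may assume that $h$ is defined on a sequence of blow-ups $W\to X$ with smooth centers. By the blow-up formula \cite{Ste21}, $\HA(W)$ is spanned by $\HA(X)$ and the exceptional divisors. As $h$ descends to $X$, the negativity lemma gives $h\in\HA(X)$. Now apply Lemmas \ref{l-lift} and \ref{l-dual}(1).
\end{proof}

\begin{lemma}\label{l-psef}
Let $X$ be a smooth pluriclosed threefold. If a line bundle $L$ on $X$ has a singular metric with semipositive curvature current, then $L$ is pseudo-effective.
\end{lemma}
\begin{proof}
The hypothesis is preserved under pull-back to a resolution. So it suffices to show that $L+[\omega]$ is big for a pluriclosed metric $\omega$. By Demailly's regularization theorem \cite{Dem92}, $L$ has a metric with analytic singularities and curvature $\Theta\geq-\omega/2$. On a log resolution $\rho$ of these singularities,
\[\rho^*\Theta=[D]+\theta+dd^c\psi,\qquad \theta+dd^c\psi\geq-\rho^*\omega/2,\]
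with $D\geq0$, $\theta$ smooth and closed, and $\psi$ bounded. Choose a small exceptional $\R$-divisor $E\geq0$ with a curvature form $\theta_E$ such that $\rho^*\omega/2-\theta_E$ is positive definite. Then $\theta+\rho^*\omega-\theta_E+dd^c\psi$ dominates a Hermitian metric. As $\psi$ has zero Lelong numbers, a second application of \cite{Dem92} replaces it by a smooth function with the same property. Hence $L+[\omega]-D-E$ is Hermitian.
\end{proof}

\subsection{Nef classes on surfaces}
Let $S$ be a smooth compact complex surface. As above, $a\in\HA(S)$ is nef if it is non-negative on $\PP(S)$. If $S$ is K\"ahler, then $\HA(S)=H^{1,1}(S,\R)$ and this is the usual notion. In that case we use the Hodge index theorem in the following form: two non-zero nef classes with product zero are proportional and have square zero.

We call $T\in\PP(S)$ a \emph{nef current} if $T\cdot C\geq0$ for every curve $C\subset S$.

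\begin{lemma}\label{l-kahler}
If the class $\beta\in H^2(S,\R)$ of a nef current $T$ is non-zero, then $S$ is K\"ahler and $\beta$ is nef.
\end{lemma}
\begin{proof}
Let $T'=\sum c_i[C_i]+R$ be the Siu decomposition of some $T'\in\PP(S)$. The Lelong numbers of $R$ vanish outside a countable set. By \cite[Corollary 6.4]{Dem92}, its class has smooth representatives with arbitrarily small negative part. Thus $T\cdot R\geq0$, and so $T\cdot T'\geq0$. In particular $\beta^2\geq0$.

If $S$ is not K\"ahler, then $b_1(S)$ is odd, and the intersection form is negative definite on the de Rham classes of closed real $(1,1)$-forms \cite[Chapter IV, \S\S2--3]{BHPV04}. This would give $\beta=0$.
\end{proof}

The next lemma is in the spirit of the Nakai--Moishezon criteria for surfaces in \cite{Buc00,Lam99}.

\begin{lemma}\label{l-surf}
Let $a\in\HA(S)$ be nef, and assume that $a\cdot T>0$ for every non-zero nef current $T$.
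\begin{enumerate}
\item There are finitely many $a$-trivial curves, and their intersection matrix is negative definite.
\item There is $c>0$ such that $a\cdot T\geq c\|T\|$ for every $T\in\PP(S)$ with no mass on these curves.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $C_1,\ldots,C_r$ be distinct $a$-trivial curves. The off-diagonal entries of $(C_i\cdot C_j)$ are non-negative, so its largest eigenvalue $\lambda$ has an eigenvector $(n_i)$ with all $n_i\geq0$. If $\lambda\geq0$, then $\sum n_i[C_i]$ is a non-zero nef current on which $a$ vanishes. Hence the matrix is negative definite, and $r\leq b_2(S)$.

(2) Otherwise there are such currents $T_j$ of mass one with $a\cdot T_j\to0$. Let $T$ be a weak limit of a subsequence. Then $\|T\|=1$ and $a\cdot T=0$. If $C$ is $a$-trivial, then $T\cdot C=\lim T_j\cdot C\geq0$ by Lemma \ref{l-dual}(2). If $a\cdot C>0$, then $T$ has no mass on $C$ because $a$ is nef, and again $T\cdot C\geq0$. So $T$ is a nef current, a contradiction.
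\end{proof}

\subsection{Blowing down and the relative minimal model program}
We will need the following two results.

\begin{theorem}[{Fujiki, \cite[Theorem 2]{Fuj75}}]\label{t-fujiki}
Let $U$ be a complex manifold, not necessarily compact, $M\subset U$ an effective divisor, and $q\colon M\to M'$ a proper surjective morphism of complex spaces. Assume that $\OO_M(-M)$ is $q$-ample and that $R^1q_*\OO_M(-jM)=0$ for all $j>0$. Then there are a complex space $U'\supset M'$ and a proper morphism $U\to U'$ which restricts to $q$ on $M$ and to an isomorphism $U\setminus M\to U'\setminus M'$.
\end{theorem}

\begin{theorem}[{\cite{Fuj22}, \cite[Theorem 2.15]{HLX26}}]\label{t-rel}
Let $X\to Z$ be a projective bimeromorphic morphism of threefolds, with $X$ terminal and strongly $\Q$-factorial. If $K_X$ is negative on some contracted curve, then there is a $K_X$-negative divisorial contraction or flip $X\dashrightarrow X'$ over $Z$. The threefold $X'$ is terminal, strongly $\Q$-factorial and projective over $Z$.
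\end{theorem}

\section{Null curves of adjoint classes}

In this section and the next, $X$, $h$ and $\alpha$ are as in Theorem \ref{t-bpf}. We call a resolution $\pi\colon W\to X$ \emph{adapted} if $h$ is defined on $W$ and
\begin{equation}\label{e-dec}
k\alpha=A+D,
\end{equation}
where $k$ is a positive integer, $A$ is Hermitian, and $D\geq0$ is an integral divisor whose support has simple normal crossings and contains the exceptional locus. Since $\alpha$ is big and being Hermitian is open, every resolution is dominated by an adapted one. We may also arrange that the strict transform of a given surface is smooth, or that the preimage of a given proper analytic subset is a divisor with simple normal crossings.

Put $V=\pi(\Supp D)$, so that $\pi^{-1}(V)=\Supp D$. By \eqref{e-dec}, $-D$ is $\pi$-nef. The negativity lemma gives
\begin{equation}\label{e-neg}
D\geq\pi^*\pi_*D\qquad\text{over }X_{\rm reg}.
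\end{equation}

A curve $C\subset X$ is \emph{null} if it is the image of an $\alpha$-trivial curve on some resolution.

\begin{lemma}\label{l-null}
If $C$ is null, then every curve on a resolution which maps onto $C$ is $\alpha$-trivial. Moreover $C\subset V$ and $K_X\cdot C<0$.
\end{lemma}
\begin{proof}
Curves lift to higher resolutions, so for the first claim we may assume that $\pi^{-1}(C)$ is a divisor with simple normal crossings. Let $P$ be a component dominating $C$. It is a projective surface, and $\alpha|_P$ is nef and trivial on the fibers of $P\to C$. Hence $\alpha|_P$ is $\lambda_P\geq0$ times the class of a general fiber. If two such components meet in a curve dominating $C$, then their numbers $\lambda_P$ vanish together. Since $\pi$ has connected fibers, either all $\lambda_P$ vanish or none does. This proves the first claim.

By \eqref{e-dec}, an $\alpha$-trivial curve lies in $\Supp D$. Finally, $h$ is positive on every curve that $\pi$ does not contract.
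\end{proof}

\begin{proposition}\label{p-types}
Let $S\subset X$ be a surface with normalization $\nu\colon S^\nu\to S$. Let $\tS$ be its strict transform on an adapted resolution, and assume that $\tS$ is smooth. There is a surjective morphism $p_S\colon S^\nu\to S'$ onto a normal space, with connected fibers, which contracts exactly the curves whose image in $X$ is null. Moreover, one of the following holds.
\begin{enumerate}
\item[(0)] $S'$ is a point, $\tS$ is projective and $\alpha|_{\tS}=0$.
\item[(1)] $S'$ is a curve. A general fiber $C$ is a smooth rational curve lying over $X_{\rm reg}$, the surface $S$ is smooth along $\nu(C)$, and $K_X\cdot C=S\cdot C=-1$.
\item[(2)] $p_S$ is bimeromorphic, and $\alpha|_{\tS}$ satisfies the hypothesis of Lemma \ref{l-surf}.
\end{enumerate}
\end{proposition}

We call $\dim S'$ the \emph{type} of $S$. It depends only on the null curves, and so not on the resolution.

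\begin{proof}
Suppose first that $\alpha|_{\tS}$ satisfies the hypothesis of Lemma \ref{l-surf}. By Grauert's criterion \cite{Gra62}, the $\alpha$-trivial curves of $\tS$ are contracted by a bimeromorphic morphism $\tS\to S'$. The curves contracted by $\tS\to S^\nu$ are among them, so this morphism factors through $S^\nu$. We are in case (2).

Otherwise there is a non-zero nef current $T$ on $\tS$ with $\alpha\cdot T=0$. Let $\beta$ be its de Rham class. By \eqref{e-dec},
\begin{equation}\label{e-Dbeta}
D\cdot\beta=-A\cdot T<0 .
\end{equation}
Thus $\beta\neq0$. By Lemma \ref{l-kahler}, $\tS$ is K\"ahler and $\beta$ is nef. It also follows from \eqref{e-Dbeta} that $\tS$ has coefficient $d>0$ in $D$.

If $\alpha|_{\tS}=0$, then $-D|_{\tS}=A|_{\tS}$ is an integral K\"ahler class, and we are in case (0). So assume that $\alpha|_{\tS}\neq0$. By the Hodge index theorem, $\beta$ is a positive multiple of $\alpha|_{\tS}$ and $\beta^2=0$. In particular $\beta$ is trivial on the curves contracted by $\pi$.

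We claim that $K_{\tS}\cdot\beta<0$. Write $K_W=\pi^*K_X+E$ with $E$ exceptional. The divisor $B=E+\tS-\frac1dD$ does not contain $\tS$, and
\[K_{\tS}=\bigl(\pi^*K_X+\tfrac1dD+B\bigr)|_{\tS}.\]
Over $X_{\rm reg}$ we have $B\leq B_0:=E+\tS-\pi^*S$ by \eqref{e-neg}. There $S$ is a hypersurface in a manifold, and by adjunction the push-forward of $-B_0|_{\tS}$ to $S^\nu$ is the conductor of $\nu$. This is an effective divisor whose support is the preimage of the non-normal locus of $S$. Since $X$ has isolated singularities, every curve with positive coefficient in $B|_{\tS}$ is therefore contracted by $\pi$. So $B\cdot\beta\leq0$. Also $K_X\cdot\beta=-h\cdot T\leq0$. The claim now follows from \eqref{e-Dbeta}.

It follows that $h^{2,0}(\tS)=0$, so $\tS$ is projective and $\beta$ is the class of a nef $\R$-divisor. By the cone theorem, $\beta=\gamma+rC_0$, where $\gamma$ is pseudo-effective, $r>0$ and $C_0$ spans a $K_{\tS}$-negative extremal ray. As $\beta^2=0$, we get $\beta\cdot C_0=0$. If $C_0$ is a $(-1)$-curve, we contract it; then $\beta$ descends to a nef class of square zero and negative canonical degree, and we repeat. Eventually $C_0^2\geq0$. Then $C_0$ is proportional to $\beta$ and is a fiber of a ruling. We obtain a fibration $\tS\to S'$ whose general fiber $C$ is a smooth rational curve with class proportional to $\beta$. It contracts exactly the $\alpha$-trivial curves, so it factors through $S^\nu$.

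The general fiber $C$ avoids the curves contracted by $\pi$, and lies over $X_{\rm reg}$. Hence
\[-2=K_{\tS}\cdot C=\pi^*K_X\cdot C+\pi^*S\cdot C+B_0\cdot C .\]
The first term is a negative integer by Lemma \ref{l-null}. So is the second, since $d\,\pi^*S\cdot C\leq D\cdot C<0$ by \eqref{e-neg} and \eqref{e-Dbeta}. The third is minus the degree of the conductor on $C$. So the three terms are $-1,-1,0$. Thus $C$ avoids the conductor, and we are in case (1).
\end{proof}

\begin{lemma}\label{l-disjoint}
If $S_1\neq S_2$ are surfaces of type $1$, then a general fiber of $S_1$ does not meet $S_2$.
\end{lemma}
\begin{proof}
Otherwise $S_1\cap S_2$ contains a curve which is horizontal for $p_{S_1}$. It is not null, so it is also horizontal for $p_{S_2}$. Let $C_i$ be a general fiber of $S_i$, viewed on $W$, and $d_i$ the coefficient of $S_i$ in $\pi_*D$. Then $S_2\cdot C_1\geq1$ and $S_1\cdot C_2\geq1$. By \eqref{e-dec} and \eqref{e-neg},
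\[0>D\cdot C_1\geq-d_1+d_2,\qquad 0>D\cdot C_2\geq d_1-d_2,\]
which is impossible.
\end{proof}

Call two points of $X$ \emph{equivalent} if they are equal or are joined by a connected chain of null curves. A \emph{null set} is an equivalence class which is not a point. Let $\mathcal N$ be the union of all null curves.

Lemma \ref{l-null} and Proposition \ref{p-types}, applied to the components of $V$, show that $\mathcal N$ is a finite union of null curves and of surfaces of types $0$ and $1$. Let $S$ have type $1$. We call a fiber $C$ of $p_S$ \emph{good} if it has the properties in Proposition \ref{p-types}(1), $p_S$ is smooth along it, and $\nu(C)$ meets no other irreducible component of $\mathcal N$. We identify a good fiber with its image in $X$.

\begin{corollary}\label{c-sets}
A surface of type $1$ has only finitely many fibers that are not good. Every null set $F$ is a compact analytic set with the following properties.
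\begin{enumerate}
\item Every curve in $F$ is null, and every surface in $F$ has type $0$.
\item For every surface $S\subset X$, the set $\nu^{-1}(F)$ is a finite union of fibers of $p_S$.
\item In a neighborhood of $F$, every point of $\mathcal N\setminus F$ lies on a good fiber.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $S$ have type $1$. A component of $\mathcal N$ which is a curve or a surface of type $0$ meets $S$ in points and null curves, hence in finitely many fibers. Together with Lemma \ref{l-disjoint}, this proves the first assertion.

A good fiber meets no other null curve, so it is a null set. The complement in $\mathcal N$ of all good fibers is a finite union of null curves and surfaces of type $0$. The remaining null sets are its connected components. This gives compactness, (1) and (3). By (1), $p_S(\nu^{-1}(F))$ is finite. Each fiber of $p_S$ maps into one equivalence class, and (2) follows.
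\end{proof}

\section{Proof of Theorem \ref{t-bpf}}

We first contract a single null set $F$. Choose an adapted resolution on which $G=\pi^{-1}(F)$ is a divisor with simple normal crossings. Until the end of Proposition \ref{p-local}, sheaves and functions are defined on a neighborhood of $F$ or $G$, which we shrink freely. In particular we may assume that $X$ is smooth outside $F$. For a coherent sheaf $\GG$ we put
\[H^i(\GG)=H^i(F,\GG|_F)=\varinjlim_{U\supset F}H^i(U,\GG),\]
where $\GG|_F$ is the topological restriction.

\begin{lemma}\label{l-finite}
Let $\GG$ be a coherent sheaf. Then $H^1(\GG)$ is finite-dimensional in each of the following cases.
\begin{enumerate}
\item $\Supp\GG$ lies in the union of an analytic set of dimension at most one and finitely many surfaces of types $0$ and $2$.
\item $\GG$ is an $\OO_S$-module for a surface $S$ of type $1$, and outside $F$ it is isomorphic to $\OO_X(-jS)|_S$ for some $j\geq0$.
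\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $\dim\Supp\GG\leq1$. Write $\Supp\GG=Y_0\cup Y_1$, where $Y_0\subset F$ and $Y_1\cap F$ is finite. Let $\GG_1\subset\GG$ be the subsheaf of sections supported on $Y_1$. Then $\GG_1|_F$ has finite support, and $\GG/\GG_1$ is coherent with compact support. Hence $H^i(\GG)$ is finite-dimensional for all $i>0$.

Next let $\GG$ be an $\OO_S$-module, where either $S$ has type $0$ or $2$, or we are in case (2). There is a coherent sheaf $\mathcal H$ near $\nu^{-1}(F)$ with
\[\nu_*\mathcal H=\mathcal Hom_{\OO_S}(\nu_*\OO_{S^\nu},\GG).\]
The evaluation map $\nu_*\mathcal H\to\GG$ is an isomorphism where $S$ is normal. So its kernel and cokernel are supported in dimension at most one. By the first paragraph, it suffices to treat $H^1(\nu_*\mathcal H)$. By Corollary \ref{c-sets}(2), this is the sum of the stalks of the coherent sheaf $R^1p_{S*}\mathcal H$ at finitely many points.

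That sheaf vanishes on a punctured neighborhood of each of these points. This is clear for types $0$ and $2$. For type $1$ the nearby fibers are good, and $\mathcal H$ is a line bundle of degree $j\geq0$ along them. So the stalks are finite-dimensional.

This proves (2). A sheaf as in (1) has a finite filtration whose quotients are of the kinds just treated.
\end{proof}

\begin{lemma}\label{l-functions}
For every $m\geq1$ there are finitely many holomorphic functions on the complex space $mD$, defined near $G$, whose common zero set is $G$.
\end{lemma}
\begin{proof}
Let $\JJ=\pi_*\OO_W(-mD)$. It is an ideal with zero set $V$. Sections of $\OO_X/\JJ$ pull back to functions on $mD$, so it suffices to cut out $F$ in $V$ by such sections.

Let $S_1,\ldots,S_r$ be the surfaces of type $1$ meeting $F$, and let $N=F\cup\bigcup S_i$. By Corollary \ref{c-sets}(3), the $S_i$ are smooth and pairwise disjoint outside $F$. Let $Y$ be either $N$ or $N\cup\Gamma$, where $\Gamma\subset V$ is an irreducible germ of a curve at a point of $F$ which is not contained in $N$. We give $Y$ its reduced structure, so that $\JJ\subset\II_Y$.

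\smallskip
\emph{Step 1. The space $H^1(\II_Y/\JJ)$ is finite-dimensional.}
Let $d_i$ be the coefficient of $S_i$ in $\pi_*D$. For $M=\sum m_iS_i$ with $1\leq m_i\leq md_i$, put
\[\II(M)=\II_Y\cap\OO_X(-M)\supset\JJ .\]
Then $\II(\sum S_i)=\II_Y$. Raise the coefficients one at a time. Each quotient $\II(M)/\II(M+S_i)$ is an $\OO_{S_i}$-module which equals $\OO_X(-m_iS_i)|_{S_i}$ outside $F$. So Lemma \ref{l-finite}(2) applies to it. The last quotient $\II(\sum md_iS_i)/\JJ$ is supported in $V$ and vanishes on a dense open subset of each $S_i$. So Lemma \ref{l-finite}(1) applies to it.

\smallskip
\emph{Step 2. If $\sigma\in H^0(\OO_Y)$ vanishes on $F$, then some section of $\OO_X/\JJ$ has the same zero set on $Y$ as $\sigma$.}
By Step 1, the map $H^0(\OO_X/\JJ)\to H^0(\OO_Y)$ has finite-dimensional cokernel. So some non-trivial linear combination of $\sigma,\sigma^2,\ldots$ lifts. Near $F$ this combination is a positive power of $\sigma$ times a unit.

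\smallskip
\emph{Step 3. There is a function $\tau$ on $N$ with zero set $F$.}
If $r=0$, take $\tau=0$. Otherwise let $\nu\colon N'=\coprod S_i^\nu\to N$ be the natural finite map. Pulling back local coordinates from the curves $S_i'$ gives a function $t$ on $N'$ with zero set $\nu^{-1}(F)$. The inclusion $\OO_N\subset\OO_F\oplus\nu_*\OO_{N'}$ is an equality outside $F$. So its image contains $0\oplus\II_F^l\,\nu_*\OO_{N'}$ for some $l$. By the Nullstellensatz, $\tau=(0,t^e)$ is a function on $N$ for $e\gg0$.

\smallskip
\emph{Step 4. Conclusion.}
Let $x\in F$. Consider the ideal of $(\OO_X/\JJ)_x$ generated by all elements of $H^0(\OO_X/\JJ)$ that vanish on $F$. Suppose that its zero set is larger than the germ of $F$. Then it contains an irreducible germ of a curve $\Gamma\not\subset F$. Step 2, applied to $\tau$, shows that $\Gamma\not\subset N$. Thus some element of $\II_{N,x}$ does not vanish identically on $\Gamma$. Its extension by zero is a function $\sigma$ on $N\cup\Gamma$, and Step 2 gives a contradiction.

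As the local ring is Noetherian, finitely many such sections cut out $F$ near $x$. The lemma follows from the compactness of $F$.
\end{proof}

\begin{proposition}\label{p-local}
There are an open neighborhood $U$ of $F$ and a proper morphism $f_U\colon U\to Z_U$ onto a normal complex space, with $f_{U*}\OO_U=\OO_{Z_U}$, whose fibers are equivalence classes of $X$.
\end{proposition}
\begin{proof}
Let $P$ be a component of $G$. Either $\dim\pi(P)\leq1$ or $\pi(P)$ has type $0$, so $P$ is projective. The nef class $\alpha|_P$ is trivial on all curves, and hence zero. By \eqref{e-dec}, $-D|_P$ is ample. Thus $\OO_W(-D)$ is ample on $G$.

Lemma \ref{l-functions} gives, for each $m$, a map $q_m$ from a neighborhood of $G$ in $mD$ to an affine space, with $q_m^{-1}(0)=G$. Since $G$ is compact, we may shrink so that $q_m$ is proper over a ball and $-D$ is $q_m$-ample. By relative Serre vanishing there is $m$ such that, over a smaller ball,
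\begin{equation}\label{e-serre}
R^1q_{1*}\OO_D(-jD)=0\qquad\text{for all }j\geq m .
\end{equation}
Holomorphic functions are constant on reduced connected compact analytic sets. Hence, near $G$, the fibers of $q_1$ and $q_m$ have the same connected components. The stalks of a higher direct image under a proper map are the cohomology groups of the topological restrictions to the fibers. So \eqref{e-serre} also holds with $q_m$ in place of $q_1$. For $l>0$, the sheaf $\OO_{mD}(-lmD)$ has a filtration with quotients $\OO_D(-jD)$, $j\geq m$. Therefore
\[R^1q_{m*}\OO_{mD}(-lmD)=0\qquad\text{for all }l>0 .\]

Apply Theorem \ref{t-fujiki} to $M=mD$ and the map $q_m$ onto its image. We obtain a proper morphism from a neighborhood of $G$ in $W$ onto a Stein space, which has $G$ as a fiber and is an isomorphism outside $D$. It contracts the fibers of $\pi$. After shrinking, it therefore descends to a neighborhood $U$ of $F$. Let $f_U\colon U\to Z_U$ be the Stein factorization. Its fibers are the maximal connected compact analytic subsets of $U$, and those of positive dimension lie in $V$.

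It remains to identify these fibers for $Z_U$ small. We may assume that every irreducible component of $V$ contained in $U$ lies in $F$. By Corollary \ref{c-sets}(2), we may also assume that $p_S(\nu^{-1}(U))$ lies in a Stein open subset of $S'$ for each surface $S\subset V$. Then every curve in $U$ is null and every surface in $U$ lies in $F$. So each fiber of $f_U$ is contained in an equivalence class.

Conversely, by Corollary \ref{c-sets}(3), the null sets other than $F$ which pass close enough to $F$ are good fibers. By Corollary \ref{c-sets}(2) and the properness of the maps $p_S$, they lie in $U$. So $f_U$ contracts them. Shrinking $Z_U$ once more finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-bpf}]
Let $f\colon X\to Z$ be the topological quotient by the equivalence relation, and put $\OO_Z=f_*\OO_X$. By Proposition \ref{p-local}, and because $\mathcal N$ is closed, every equivalence class has a basis of saturated neighborhoods. So $Z$ is Hausdorff. It is covered by $X\setminus\mathcal N$ and the spaces $Z_U$. Thus $Z$ is a threefold and $f$ is a bimeromorphic morphism which contracts exactly the null curves.

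We check that $-K_X$ is $f$-ample. It is positive on contracted curves by Lemma \ref{l-null}. If $S$ has type $0$, then $-K_X|_{\tS}=h|_{\tS}$ is nef. It is also big, since on a suitable resolution $h$ is the sum of a Hermitian class and an effective exceptional divisor. Hence $K_X^2\cdot S>0$. The components of the fibers of $f$ are Moishezon, so $-K_X$ is ample on every fiber by the Nakai--Moishezon criterion \cite[Theorem 3.11]{Kol90}. So $f$ is projective.

Now let $\pi$ be an adapted resolution. Then $\mu=f\circ\pi$ is a resolution of $Z$, and by Lemma \ref{l-null} a curve in $W$ is contracted by $\mu$ if and only if it is $\alpha$-trivial. In particular $\alpha$ descends to $Z$. Fix a Hermitian form $g$ on $Z$. We must find $c>0$ with
\begin{equation}\label{e-goal}
\alpha\cdot T\geq c\,\langle T,\mu^*g\rangle\qquad\text{for all }T\in\PP(W).
\end{equation}
Every $T\in\PP(W)$ is the sum of an element of $\PP(W)$ with no mass on $D$ and of elements of $\PP(P)$, where $P$ runs over the components of $D$. We treat these summands separately.

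If $T$ has no mass on $D$, then $k\alpha\cdot T\geq A\cdot T$ by Lemma \ref{l-dual}(2). This bounds $\alpha\cdot T$ below by a fixed positive multiple of $\|T\|$, and \eqref{e-goal} follows.

Let $T\in\PP(P)$. If $\mu(P)$ is a point, then the right-hand side of \eqref{e-goal} is zero, and $\alpha$ is nef.

Suppose that $\mu(P)$ is a curve. Then $P$ is projective. Let $q\colon P\to B$ be the Stein factorization and $\phi$ the class of a fiber. By the Hodge index theorem, $\alpha|_P=\lambda\phi$. Here $\lambda>0$, since $P$ contains a curve that $\mu$ does not contract. The form $\mu^*g|_P$ is the pull-back of a $2$-form on $B$. So it is closed, and its class is a multiple of $\phi$. Both sides of \eqref{e-goal} are thus fixed multiples of $\phi\cdot T\geq0$, and the inequality holds for small $c$.

Finally, suppose that $\mu(P)$ is a surface. Then $P$ is the strict transform of a surface of type $2$. On the $\alpha$-trivial curves of $P$ both sides of \eqref{e-goal} vanish. For currents with no mass on these curves, \eqref{e-goal} follows from Lemma \ref{l-surf}(2).

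Hence $\alpha$ is positive on $Z$.
\end{proof}

\section{Proof of Theorem \ref{t-mmp}}

We first construct one step of the program.

\begin{proposition}\label{p-step}
Let $X$ be a pluriclosed, terminal and strongly $\Q$-factorial threefold such that $K_X$ is pseudo-effective but not nef. Then there is a $K_X$-negative divisorial contraction or flip $X\dashrightarrow X'$ such that $X'$ is pluriclosed, terminal and strongly $\Q$-factorial, and $K_{X'}$ is pseudo-effective.
\end{proposition}
\begin{proof}
Let $h$ be a positive class on $X$ and put
\[s=\sup\{t\geq0\mid h+tK_X\text{ is nef}\}.\]
Then $s>0$ by Lemma \ref{l-basic}(1). Nefness of these classes is tested on one fixed resolution, so it is a closed condition. Hence $s<\infty$, as $K_X$ is not nef, and $\alpha=K_X+h/s$ is nef. It is big because $h$ is big and $K_X$ is pseudo-effective. Let $f\colon X\to Z$ be the morphism given by Theorem \ref{t-bpf}.

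If $f$ were an isomorphism, then $\alpha$ would be positive on $X$. By Lemma \ref{l-basic}(1), $\alpha+\epsilon K_X$ would be nef for small $\epsilon>0$, against the choice of $s$. So $f$ contracts a curve, and $K_X$ is negative on it. Theorem \ref{t-rel} gives a divisorial contraction or flip $X\dashrightarrow X'$, where $X'$ is terminal, strongly $\Q$-factorial and projective over $Z$. Since $Z$ is pluriclosed, so is $X'$, by Lemma \ref{l-basic}(1).

The map $X\dashrightarrow X'$ extracts no divisor. So on a common resolution $K_X=K_{X'}+E$, with $E$ exceptional over $X'$. By Lemma \ref{l-basic}(3), $K_{X'}$ is pseudo-effective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-mmp}]
Assume (1). As long as the canonical class is not nef, Proposition \ref{p-step} lets us continue the sequence $X_0\dashrightarrow X_1\dashrightarrow\cdots$. We show that it stops.

Fix a resolution $W$ of $X$. Let $P_1,\ldots,P_r\subset W$ be the strict transforms of the divisors contracted by $X\dashrightarrow X_n$. Suppose that $\sum a_iP_i$ is zero in $H^2(W,\R)$. Its pull-back to a common resolution of $W$ and $X_n$ is numerically trivial and exceptional over $X_n$. By the negativity lemma all $a_i$ vanish. Hence there are at most $b_2(W)$ divisorial contractions in the sequence.

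A sequence of terminal threefold flips is finite by Shokurov's argument \cite[Theorem 6.17]{KM98}, which uses only compactness, as we recall. A compact terminal threefold has finitely many exceptional divisors of discrepancy less than $1$. A flip does not decrease any discrepancy. The flipped threefold is smooth at a general point of a flipped curve, so blowing up this curve gives a divisor of discrepancy $1$. Before the flip, the discrepancy of that divisor was strictly smaller. So the number of exceptional divisors of discrepancy less than $1$ drops at every flip. This proves (2).

Clearly (2) implies (3). Assume (3), and let $X'$ be a terminal model with $K_{X'}$ nef. On a common resolution $W$ we have
\[K_X+E=K_W=K_{X'}+E',\]
where $E$ is exceptional over $X$ and $E'\geq0$. The right-hand side is pseudo-effective by Lemma \ref{l-basic}(2). Hence so is $K_X$, by Lemma \ref{l-basic}(3).
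\end{proof}

\begin{proof}[Proof of Corollary \ref{c-kappa}]
The class of a pluriclosed metric is positive on $X$. A non-zero pluricanonical section defines a singular metric on $K_X$ with semipositive curvature current. So in both cases $K_X$ is pseudo-effective by Lemma \ref{l-psef}, and Theorem \ref{t-mmp} applies.
\end{proof}

\end{document}
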